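\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\defi}[1]{{\bfseries\upshape\sffamily #1}}
\newcommand{\bw}{\bigwedge\nolimits}
\newcommand{\oo}{\otimes}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Ga}{\mathbf{G}_{\mathrm a}}
\newcommand{\lra}{\longrightarrow}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title{Divided powers and the extra syzygies of canonical curves}
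\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be any smooth curve of genus $2j+1$ and maximal gonality. In characteristic zero, the middle Betti number of its canonical embedding vanishes. We give a closed formula for this number in every characteristic $p>\sqrt j$, and we determine it up to a factor of $\log_p j$ for the remaining primes. The formula proves all the values in odd characteristic that Bopp and Schreyer conjectured from experiments. It follows from an integral form of the theorem of Hirschowitz--Ramanan and Voisin, in which the extra syzygies come from the cokernel of the map from a divided power to a symmetric power of the standard $\SL_2$-representation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Our aim is to measure the failure of Green's conjecture in positive characteristic for curves of odd genus. Let $C$ be a smooth curve of genus $g=2j+1\geq5$ over an algebraically closed field $\kk$. Assume that $C$ has \defi{maximal gonality}, meaning that no line bundle of degree $j+1$ has two independent sections. The \defi{middle Betti number} of $C$ is
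\[
\beta(C)=\dim K_{j,1}(C,\omega_C)=\dim K_{j-1,2}(C,\omega_C),
\]
and Green's conjecture \cite{green} for $C$ says that it is zero. In characteristic zero this was proved by Voisin \cite{voisin-odd} for general $C$, and it then follows for all $C$ of maximal gonality from the work of Hirschowitz and Ramanan \cite{HR}.

In characteristic $p\geq j$ the vanishing still holds for general $C$ \cite{AFPRW,RS-bigraded}. The proofs rely on Hermite reciprocity and Koszul modules, and are surveyed in \cite{RS}. A weaker vanishing theorem for Koszul modules holds in all characteristics \cite{RV}. On the other hand, Schreyer \cite{schreyer} and Mukai \cite{mukai} found $\beta=1$ for $(g,p)=(7,2)$ and $\beta=6$ for $(g,p)=(9,3)$. Eisenbud and Schreyer \cite{ES} tabulated the exceptional primes for K3 carpets of genus at most $15$. By sampling random curves, Bopp and Schreyer \cite[Table~1]{BS} arrived at the following conjectural generic values in odd genus:
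\begin{equation}\label{eq:table}
\begin{array}{c|ccccccccc}
g&7&9&11&11&13&13&15&15&15\\
p&2&3&2&3&2&5&2&3&5\\ \hline
\beta&1&6&28&10&64&120&299&390&315
\end{array}
\end{equation}
To explain these numbers, we define
\[
\kappa_i=\frac{2i-j}{j+1}\binom{2i}{i+1}\binom{2j-2i}{j-i+1}\qquad\text{for }0\leq i\leq j.
\]
Note that $\kappa_{j-i}=-\kappa_i$ and $\kappa_0=\kappa_j=0$. Writing $v_p$ for the $p$-adic valuation, we put
\[
\ell=\sum_{i=1}^{j}v_p(i)\,\kappa_i\qquad\text{and}\qquad\nu=\lfloor\log_pj\rfloor-v_p(j).
\]

\begin{theorem}\label{thm:main}
Let $C$ be any smooth curve of genus $2j+1$ and maximal gonality in characteristic $p>0$. If $j<p^2$, then
\[
\beta(C)=\sum_{\substack{0\leq i\leq j\\ p\mid i}}\frac{2i-j}{j+1}\binom{2i}{i+1}\binom{2j-2i}{j-i+1}.
\]
For arbitrary $j$, we have $\beta(C)=0$ if $\nu=0$, and $0<\ell/\nu\leq\beta(C)\leq\ell$ if $\nu>0$. In particular, $\beta(C)=\ell$ whenever $\nu\leq1$.
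\end{theorem}

For instance, $(g,p)=(15,3)$ gives $\kappa_3+\kappa_6=-105+495=390$. In genus $17$ we obtain $708$, $700$ and $2002$ for $p=3$, $5$ and $7$. Theorem~\ref{thm:main} proves every entry of \eqref{eq:table} except those for $(11,2)$ and $(15,2)$, where it gives only $23\leq\beta\leq46$ and $195\leq\beta\leq390$. We do not determine the exact value when $\nu\geq2$, and we do not treat even genus. The following integral statement, however, holds for all $j$ and $p$.

\begin{theorem}\label{thm:integral}
Let $C$ be a smooth proper curve of genus $2j+1$ over the Witt vectors $W(\kk)$, whose closed fiber has maximal gonality. Then $K_{j,1}(C,\omega_C)=0$, while $K_{j-1,2}(C,\omega_C)$ has length $\ell$ and is annihilated by $p^\nu$.
\end{theorem}

The numbers $\kappa_i$ have a meaning in characteristic zero. Let $V=\rH^0(C,\omega_C)$, and consider
\[
B_{a,b}=\ker\left(\bw^aV\oo\bw^bV\lra\bw^{a-1}V\oo\bw^{b-1}V\oo\rH^0(C,\omega_C^{2})\right),
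\]
where the map removes one form from each factor and multiplies the two. For $b=1$ this is the space of Koszul cycles, so the case $b=1$ of the next result is the theorem of Hirschowitz--Ramanan and Voisin.

\begin{theorem}\label{thm:zero}
Let $C$ have genus $2j+1$ and maximal gonality in characteristic zero. If $a\geq b\geq1$ and $a+b=j+1$, then $\dim B_{a,b}-\dim B_{a+1,b-1}=\kappa_a$.
\end{theorem}

As explained in \cite{RS}, Hermite reciprocity is the genus zero case of Voisin's description of exterior powers as sections on a symmetric product \cite{voisin-even}, and in characteristic $p$ it requires one to distinguish divided from symmetric powers. We work on the symmetric products of $C$ itself, and find that the same distinction accounts for all of $\beta(C)$. In Section~\ref{sec:residues} we define complexes $\bS(a,b)$ such that $\bS(a,1)$ computes Koszul cohomology. In Section~\ref{sec:sl2} we construct an exact functor on representations of $\SL_2=\SL(U)$. Up to duals and shifts, it sends $\Sym^{j-1}U$ to $\bS(j,1)$ and $\D^{j-1}U$ to $\bS(0,j+1)$. A duality theorem, proved in Section~\ref{sec:duality}, forces the second complex to be acyclic. The Koszul cohomology is therefore the value of the functor on the torsion module $\Sym^{j-1}U/\D^{j-1}U$. Its length is computed in Sections~\ref{sec:euler} and~\ref{sec:syzygies}.

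The use of symmetric products to study syzygies goes back to \cite{voisin-even,EL}; see also \cite{agostini}. The closest precedent for our method is the work of Truong \cite[Section~2]{truong}. There the two projections of $C_a\times C_b$, the trace map and Serre duality are used in characteristic zero to compare syzygies of paracanonical curves. What we add is the action of $\SL_2$ and the treatment of the trace over the integers.

\subsection*{Notation}
We write $A$ for either $W(\kk)$ or an algebraically closed field of characteristic zero. From now on $C$ is a smooth proper curve of genus $g$ over $A$, with canonical bundle $\omega$, and $V=\rH^0(C,\omega)$. We set
\[
K_{i,q}=\operatorname{Tor}_i^{\Sym V}\Big(\bigoplus\nolimits_{n\geq0}\rH^0(C,\omega^n),A\Big)_{i+q}.
\]
We fix $d\geq1$ such that $h^0(D)=1$ for every effective divisor $D$ of degree at most $d$ on the closed fiber, and hence on every geometric fiber. For the theorems above, $d=j+1$.

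The letter $U$ denotes a free module with basis $u_1,u_2$, and $\D^mU\subseteq U^{\oo m}$ is the submodule of symmetric tensors. Identities between maps of free $A$-modules are checked over an algebraic closure of the fraction field, and $x$ denotes a point of $C$ over that field. Our reference for the cohomology of algebraic groups is \cite{jantzen}.

\section{Symmetric products and residues}\label{sec:residues}

\subsection{Tautological bundles}
For a line bundle $L$ on $C$, let $L^{[b]}$ be the bundle on the symmetric product $C_b$ with fiber $\rH^0(L|_D)$ at $D$, and let $N_L=\det L^{[b]}$. On $\mathbf P^1$, the $L^{[b]}$ are the Schwarzenberger bundles. Evaluation gives an isomorphism \cite[(2.11)]{voisin-even}
\begin{equation}\label{eq:voisin}
\bw^b\rH^0(C,L)\simeq\rH^0(C_b,N_L).
\end{equation}
This holds over every algebraically closed field. Indeed, a section of $N_L$ pulls back to a skew-symmetric tensor on $C^b$ that vanishes on the diagonals. Such a tensor is alternating even in characteristic two, because squares of independent sections are then independent. It follows that \eqref{eq:voisin} holds in families whenever $\rH^0(L)$ commutes with base change.

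We recall some standard facts. We have $\omega^{[b]}=\Omega_{C_b}$, so $N_\omega=\omega_{C_b}$. For $z\in C(A)$, the divisor $X_z=z+C_{b-1}$ is ample, and
\[
N_{L(z)}=N_L(X_z),\qquad N_L|_{X_z}=N_{L(-z)}\oo L|_z.
\]
If $\Delta\subset C_a\times C_b$ is the incidence divisor, then $(N_L\boxtimes\mc O)(-\Delta)$ is the family of line bundles $N_{L(-D)}$ on $C_a$, parametrized by $D\in C_b$. For $b\leq d$ there is an exact sequence of vector bundles
\[
0\lra M_b\lra V\oo\mc O_{C_b}\lra\omega^{[b]}\lra0.
\]
A choice of generator $\vol\in\bw^gV$ identifies $\bw^{g-b}M_b$ with $\omega_{C_b}^{-1}$.

\subsection{Residue complexes}
Let $Z\subset C(A)$ be a finite set of disjoint sections. For $J\subseteq Z$, put $V_J=\rH^0(\omega(Z-J))$ and $X_J=\bigcap_{z\in J}X_z\simeq C_{b-|J|}$. Taking residues identifies $N_{\omega(Z)}|_{X_J}$ with $N_{\omega(Z-J)}$. The divisors $X_z$ have normal crossings, so the tensor product of the complexes $\mc O(X_z)\to\mc O_{X_z}(X_z)$ resolves $\mc O_{C_b}$. Given a vector bundle $\mc G$, we tensor this resolution with $\omega_{C_b}\oo\mc G$ and take sections. The result is the \defi{residue complex}
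\[
\Res^n_Z(\mc G)=\bigoplus_{|J|=n}\rH^0(X_J,\mc G\oo N_{\omega(Z-J)}).
\]

We always assume that $Z$ is \defi{large}. By this we mean that $|Z|>2g$ and that, on the closed fiber, the following bundles have no higher cohomology:
\[
\big(N_{\omega(Z-D)}\boxtimes N_{\omega(Z-D')}\big)(-\Delta)\ \text{ on }C_a\times C_b,\qquad N_{\omega(Z-D)}\oo\bw^aM_b\ \text{ on }C_b.
\]
Here $a+b\leq g$, we require $b\leq d$ for the second bundle, and $D,D'$ are any effective divisors of degree at most $2g$. Fujita's theorem \cite{fujita} says that, in any characteristic, Serre vanishing holds uniformly after twisting by nef line bundles. Hence every $Z$ with enough elements is large. The Koszul resolutions of the $\mc O_{X_J}$ now show that $\Res_Z(\bw^aM_b)$ is a complex of free $A$-modules which computes $\RG(C_b,\omega_{C_b}\oo\bw^aM_b)$ and commutes with base change.

To compute with these complexes we place them inside the algebra
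\[
\Lambda=\bw(V_\emptyset\oo U)\oo\Sym(A^Z\oo U).
\]
Denote its polynomial variables by $e_{z,s}$, for $z\in Z$ and $s=1,2$. Let $\Lambda_{a,b}$ be the part of degree $a$ in $u_1$ and degree $b$ in $u_2$. We write $\psi_{x,s}$ and $r_{z,s}$ for contraction, in the factor $V_\emptyset\oo u_s$, with evaluation at $x$ and with the residue at $z$. These operators anticommute. The operator $\psi_{z,s}$ also makes sense on elements with no pole at $z$. We give $\Lambda$ the differential
\[
\partial=\sum_{z,s}e_{z,s}\,r_{z,s}.
\]
The group $\GL(U)\ltimes U^\vee$ acts on $\Lambda$, where $\xi\in U^\vee$ acts by the translation $e_{z,s}\mapsto e_{z,s}+\xi(u_s)$. This action commutes with $\partial$, because the residues of a differential form add up to zero.

For $b\leq d$ and $a+b\leq g$, let $F_{a,b}=\Res_Z(\bw^aM_b)$. By \eqref{eq:voisin}, this is the subcomplex of $\Lambda_{a,b}$ consisting of the elements
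\[
\phi=\sum_J\phi_J\prod_{z\in J}e_{z,2},\qquad\phi_J\in\bw^a(V\oo u_1)\oo\bw^{b-|J|}(V_J\oo u_2),
\]
that satisfy
\begin{equation}\label{eq:F}
\psi_{x,1}\psi_{x,2}\phi_J=0\ \text{ for }x\notin Z,\qquad\psi_{z,1}\phi_J=0\ \text{ for }z\in J.
\end{equation}
Two commuting copies of $\Ga$ preserve these conditions. The first is given by $u_1\mapsto u_1+tu_2$, and the second by $e_{z,2}\mapsto e_{z,2}+t$. Their coefficients of $t^r$ are operators
\[
\sigma^{(r)}\colon F_{a+r,b-r}\lra F_{a,b},\qquad\tau^{(r)}\colon F_{a,b}\lra F_{a,b-r},
\]
which commute with $\partial$ and preserve the exterior degree.

\subsection{The complexes $\bS(a,b)$}
We now take homology with respect to $\sigma$ and cohomology with respect to $\tau$. Let $\mathfrak d$ be the augmentation ideal of the divided power algebra in one variable, with graded dual $\mathfrak d^\vee=tA[t]$. For $b\leq d$ and $a+b\leq g$, define $\bS(a,b)$ as the total complex of
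\[
\bigoplus_{m,n,r,s\geq0}(\mathfrak d^{\oo m})_r\oo F_{a+r,\,b-r-s}\oo\big((\mathfrak d^\vee)^{\oo n}\big)_s.
\]
Its three differentials are the normalized bar differential for $\sigma$, the map $\partial$, and the normalized cobar (Hochschild) differential for $\tau$. An element of polynomial degree $k$ in the displayed summand has cohomological degree $k+s+n-m$. Thus $\bS(a,b)$ is a bounded complex of finite free $A$-modules.

\begin{lemma}\label{lem:koszul}
For $1\leq a<g$ we have $\rH^0\bS(a,1)=K_{a,1}$ and $\rH^1\bS(a,1)=K_{a-1,2}$, and the remaining cohomology vanishes. The same holds after base change to the closed fiber.
\end{lemma}

\begin{proof}
The complex lies in degrees $-1,\dots,2$, and reads
\[
\bw^{a+1}V\overset{\sigma}{\lra}\rH^0\big(\bw^aM_1\oo\omega(Z)\big)\overset{\partial}{\lra}\bigoplus_{z\in Z}\bw^aM_1|_z\overset{\tau}{\lra}\bw^aV.
\]
Up to sign, the first map is comultiplication, which is injective. The last map is the sum of the inclusions. It is surjective because the evaluations at points of $Z$ span $V^\vee$ and $a<g$. The two middle cohomology groups are
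\[
\rH^0\big(\bw^aM_1\oo\omega\big)\big/\bw^{a+1}V\quad\text{and}\quad\ker\Big(\rH^1\big(\bw^aM_1\oo\omega\big)\to\bw^aV\oo\rH^1(\omega)\Big).
\]
The sequence $0\to\bw^aM_1\oo\omega\to\bw^aV\oo\omega\to\bw^{a-1}M_1\oo\omega^2\to0$ identifies them with $K_{a,1}$ and $K_{a-1,2}$.
\end{proof}

\section{The action of $\SL_2$}\label{sec:sl2}

The two indices play different roles in the definition of $\bS(a,b)$. In this section we restore the symmetry between them. Let $G=\SL(U)$.

\begin{theorem}\label{thm:sl2}
For each $\delta\leq g$ there is a bounded complex $\mathbf X_\delta$ of $G$-modules, finite and free over $A$, such that for $a+b=\delta$ and $b\leq d$,
\[
\bS(a,b)^\vee\simeq\begin{cases}
\RG(G,\mathbf X_\delta\oo\Sym^{a-b}U)&\text{if }a\geq b,\\
0&\text{if }a=b-1,\\
\RG(G,\mathbf X_\delta\oo\D^{b-a-2}U)[-1]&\text{if }a\leq b-2.
\end{cases}
\]
\end{theorem}

Let $Y\subseteq\Lambda$ be the set of elements $\phi$ with the following two properties.
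\begin{enumerate}
\item $\psi_{x,1}\psi_{x,2}\phi=0$ for all $x\notin Z$.
\item For each $z\in Z$ we can write $\phi=\phi_0+e_{z,1}\phi_1+e_{z,2}\phi_2$, where no $\phi_i$ involves $e_{z,1}$ or $e_{z,2}$, the elements $\phi_1,\phi_2$ have no pole at $z$, and $\psi_{z,2}\phi_1=\psi_{z,1}\phi_2$.
\end{enumerate}
Both conditions are invariant under $\GL(U)\ltimes U^\vee$, and $F_{a,b}\subseteq Y_{a,b}$ by \eqref{eq:F}. We compare $Y_{a,b}$ with the residue complex in two sets of variables,
\[
Y'_{a,b}=\bigoplus_{I,J\subseteq Z}\rH^0(X_I\times X_J,\mc L),\qquad\mc L=\big(N_{\omega(Z)}\boxtimes N_{\omega(Z)}\big)(-\Delta)\ \text{ on }C_a\times C_b.
\]

\begin{lemma}\label{lem:Y}
For $a+b\leq g$, the module $Y_{a,b}$ is a subcomplex of $\Lambda_{a,b}$, and it embeds quasi-isomorphically into $Y'_{a,b}$.
\end{lemma}

\begin{proof}
Put $E_z=X_z\times C_b$ and $E'_z=C_a\times X_z$. There is an injective quasi-isomorphism
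\[
[\mc O\to\mc O_{E_z\cup E'_z}]\hookrightarrow[\mc O\to\mc O_{E_z}]\oo[\mc O\to\mc O_{E'_z}].
\]
All of these divisors cross normally, so the tensor product over $z\in Z$ is again an injective quasi-isomorphism. Twist it by $\mc L$. Since $Z$ is large, Koszul resolutions show that no term on either side has higher cohomology. Taking sections therefore gives a quasi-isomorphism to $Y'_{a,b}$ from
\[
\bigoplus_{H\subseteq Z}\rH^0\Big(\bigcap_{z\in H}(E_z\cup E'_z),\mc L\Big).
\]
It remains to identify this complex with $Y_{a,b}$.

An element of the summand indexed by $H$ is a collection of sections $\phi_{I,J}$ on the components $X_I\times X_J$, where $I\sqcup J=H$, which agree along the intersections of codimension one. On such a component, $\Delta$ restricts to the incidence divisor plus $\sum_{z\in J}E_z+\sum_{z\in I}E'_z$. Hence $\mc L$ restricts to $(N_{\omega(Z-H)}\boxtimes N_{\omega(Z-H)})(-\Delta)$. By \eqref{eq:voisin}, the section $\phi_{I,J}$ is an element of $\bw^{a-|I|}V_H\oo\bw^{b-|J|}V_H$ satisfying (1). We view it as the coefficient of $\prod_{z\in I}e_{z,1}\prod_{z\in J}e_{z,2}$ in an element of $\Lambda$, and the differential then becomes $\partial$.

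Finally, near a general point of $E_z\cap E'_z$ in a stratum with $z\notin I\sqcup J$, a local section of $\mc L$ has the form
\[
\zeta=(t_1-t_2)\,f\,\frac{dt_1\,dt_2}{t_1t_2},
\]
where we suppress the other variables. Both $\psi_{z,2}r_{z,1}\zeta$ and $\psi_{z,1}r_{z,2}\zeta$ equal $f(0,0)$, up to the same sign. Agreement along $E_z\cap E'_z$ is therefore the last equation in (2).
\end{proof}

\begin{lemma}\label{lem:invariants}
Let $\Ga$ act on $Y$ by $e_{z,1}\mapsto e_{z,1}+t$, and give $t$ bidegree $(1,0)$. For $b\leq d$ and $a+b\leq g$, the natural map $F_{a,b}\to\RG(\Ga,Y)_{a,b}$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $\mc V$ and $\mc Q=\bigoplus_{z\in Z}\mc Q_z$ be the bundles on $C_b$ whose fibers at $D$ are $\rH^0(\omega(Z-D))$ and $\bigoplus_z\omega(Z-D)|_z$. Since $b\leq d$, we have $\rH^1(\omega(-D))=\rH^1(\omega)$. This gives an exact sequence
\[
0\lra M_b\lra\mc V\lra\mc Q\overset{\rho}{\lra}\mc O\lra0,
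\]
in which $\rho$ is the sum of the residues. The group $\Ga$ acts on the Koszul complex $\mc K=\bw\mc V\oo\Sym\mc Q$ by $q\mapsto q+t\rho(q)$. Locally the sequence splits, and $\mc K$ is then equivariantly quasi-isomorphic to $\bw M_b\oo\mc O[e]$, with $\Ga$ translating $e$. The regular representation has no higher cohomology, so $\bw^aM_b\to\RG(\Ga,\mc K)_a$ is a quasi-isomorphism.

Let $\mc V_I=\ker(\mc V\to\bigoplus_{z\in I}\mc Q_z)$, and consider the $\Ga$-stable subcomplex
\[
\mc K'=\bigoplus_I\bw\mc V_I\oo\bigotimes_{z\in I}\mc Q_z\ \subseteq\ \mc K.
\]
We claim that this inclusion is a quasi-isomorphism in total degrees $a\leq g$. Filter both sides by the size of the support $I$ of a monomial in $\Sym\mc Q$. For $|I|\leq g$, the map $\mc V\to\bigoplus_{z\in I}\mc Q_z$ is surjective. The graded piece of $\mc K$ indexed by $I$ is the Koszul complex of this map, tensored with $\bigotimes_{z\in I}\mc Q_z$. Its cohomology is the corresponding summand of $\mc K'$, as claimed.

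Pushing forward along $C_a\times C_b\to C_b$ and using \eqref{eq:voisin}, we get $Y'_{a,b}=\Res_Z(\mc K'_a)$. This gives an action of $\Ga$ on $Y'$. On both $Y$ and $Y'$ the action deletes elements from $I$ and applies the natural inclusions, so the embedding of Lemma~\ref{lem:Y} is equivariant. Since $Z$ is large, $\Res_Z$ computes $\RG(C_b,\omega_{C_b}\oo-)$ on $\bw^aM_b$ and on the terms of $\mc K'_{a'}$ for $a'\leq a$. The lemma follows by applying $\Res_Z$ to the quasi-isomorphism from $\bw^aM_b$ to the degree $a$ part of the normalized Hochschild complex of $\mc K'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sl2}]
The normalized Hochschild complex $\bigoplus_nY\oo(\Sym^{>0}U)^{\oo n}$ computes $\RG(U^\vee,Y)$ and carries an action of $\GL(U)$. Let $\mathbf Y_\delta$ be its part of degree $\delta$ in $U$. We place an element of exterior degree $h$ in the $n$-th summand in cohomological degree $\delta-h+n$. Then $\mathbf Y_\delta$ is a bounded complex of finite free modules, and we put $\mathbf X_\delta=\mathbf Y_\delta^\vee$.

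Write $U^\vee=\Ga\times\Ga$. By Lemma~\ref{lem:invariants} and the Hochschild--Serre spectral sequence, the inclusion
\[
\bigoplus_nF\oo(u_2A[u_2])^{\oo n}\ \subseteq\ \bigoplus_nY\oo(\Sym^{>0}U)^{\oo n}
\]
is a quasi-isomorphism in each bidegree $(a,b)$ with $b\leq d$ and $a+b\leq g$. The left side is the cobar complex for $\tau$. The inclusion commutes with the $\sigma^{(r)}$, which act on the left side only through $F$, since $u_2$ is fixed. Hence $\bS(a,b)$ is quasi-isomorphic to the part of bidegree $(a,b)$ in the bar complex of $\mathbf Y_\delta$ for $\sigma$.

Let $B\subset G$ be the Borel subgroup fixing the line of $u_2$, and let $A_\mu$ be its character of weight $\mu$, where $u_1$ has weight $1$. Dualizing and inducing from $B$ to $G$ \cite[I.4.5, I.4.8]{jantzen}, we obtain
\[
\bS(a,b)^\vee\simeq\RG(B,\mathbf X_\delta\oo A_{a-b})\simeq\RG\big(G,\mathbf X_\delta\oo\RG(\mathbf P^1,\mc O(a-b))\big).
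\]
The three cases now follow from the cohomology of line bundles on $\mathbf P^1$.
\end{proof}

\section{Duality}\label{sec:duality}

For $b=1$, the next result is the usual symmetry of the Betti table of a canonical curve. Its proof shows that Serre duality on $C_b$ interchanges $\sigma$ and $\tau$, together with all of their divided powers. Let $Z'$ be a large set of sections disjoint from those in $Z$, and write $F'$ and $\bS'$ for the associated complexes.

\begin{theorem}\label{thm:duality}
If $a+b+c=g$ and $b\leq d$, then $\bS(a,b)^\vee\simeq\bS'(c,b)[b]$.
\end{theorem}

Applying the theorem twice shows that $\bS(a,b)$ is independent of $Z$ up to quasi-isomorphism, so we omit the prime in later sections.

\begin{proof}
For an ordered set $J$ of points, let $\psi_{J,2}$ be the product of the $\psi_{z,2}$ for $z\in J$, and let $\psi_J$ be the analogous contraction on $\bw V$. Take $\phi\in F_{a,b}$ and $\phi'\in F'_{c,b}$, of polynomial degrees $n$ and $b-n$. We define
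\[
(\phi,\phi')=\sum_{\substack{J\subseteq Z,\ |J|=n\\J'\subseteq Z',\ |J'|=b-n}}\frac{\psi_{J',2}\,\phi_J\wedge\psi_{J,2}\,\phi'_{J'}}{\psi_{J'}\psi_J\vol}.
\]
The numerator lies in the fiber of $\bw^{g-b}M_b$ at $J+J'$, and the denominator generates this fiber. Each ratio is therefore an element of $A$, and it does not depend on the orderings.

Up to a sign depending only on the degrees, this pairing is the product of resolutions
\[
\Res_Z\big(\bw^aM_b\big)\oo\Res_{Z'}\big(\bw^cM_b\big)\lra\Res_{Z\cup Z'}(\mc O),
\]
followed by the sum of the coordinates on $\Res^b_{Z\cup Z'}(\mc O)$. By the residue theorem, this sum kills boundaries. It thus induces a surjection $\rH^b(\omega_{C_b})\to A$, which must be an isomorphism. Serre duality now implies that the pairing gives a quasi-isomorphism $F'_{c,b}[b]\to F_{a,b}^\vee$.

Let $h=a+b-n$ be the exterior degree of $\phi$, and set $\langle\phi,\phi'\rangle=(-1)^{hn}(\phi,\phi')$. We claim that, for elements of the appropriate degrees,
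\begin{equation}\label{eq:adjoint}
\begin{gathered}
\langle\partial\phi,\phi'\rangle=(-1)^h\langle\phi,\partial\phi'\rangle,\\
\langle\sigma^{(r)}\phi,\phi'\rangle=\langle\phi,\tau^{(r)}\phi'\rangle,\qquad
\langle\tau^{(r)}\phi,\phi'\rangle=\langle\phi,\sigma^{(r)}\phi'\rangle.
\end{gathered}
\end{equation}

For the first identity, take $|J|=n$ and $|J'|=b-n-1$, and consider the differential form
\[
x\longmapsto\frac{\psi_{J',2}\psi_{x,2}\,\phi_J\wedge\psi_{x,2}\psi_{J,2}\,\phi'_{J'}}{\psi_{J'}\psi_x\psi_J\vol}.
\]
Since $b\leq d$, the denominator vanishes only on $J\cup J'$, and there to order one. The numerator vanishes at these points too. So the form has at most simple poles, located on $(Z\setminus J)\cup(Z'\setminus J')$. Adding the residues over all $J,J'$ gives $(\partial\phi,\phi')+(-1)^n(\phi,\partial\phi')=0$, which is the first identity.

For the second identity, note that moving $\psi_{z,2}$ past the substitution $u_1\mapsto u_1+tu_2$ turns it into $\psi_{z,2}+t\psi_{z,1}$. Therefore
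\[
\psi_{J',2}\,\sigma^{(r)}\phi_J=\sum_{R\subseteq J',\ |R|=r}\pm\,\psi_R\,\psi_{J'\setminus R,2}\,\phi_J,
\]
with the same signs as in $\psi_{J'}=\pm\psi_R\psi_{J'\setminus R}$. Fix $R$, and put $\alpha=\psi_{J'\setminus R,2}\phi_J$ and $\alpha'=\psi_{J,2}\phi'_{J'}$. By \eqref{eq:F} we have $\psi_z\alpha'=0$ for $z\in R$, so $\psi_R\alpha\wedge\alpha'=\psi_R(\alpha\wedge\alpha')$. It follows that
\[
\frac{\psi_R\alpha\wedge\alpha'}{\psi_R\psi_{J'\setminus R}\psi_J\vol}=\frac{\alpha\wedge\alpha'}{\psi_{J'\setminus R}\psi_J\vol}.
\]
Since $(\tau^{(r)}\phi')_{J''}=\sum_{|R|=r}\phi'_{J''\sqcup R}$, summation gives $(\sigma^{(r)}\phi,\phi')=(\phi,\tau^{(r)}\phi')$. The operator $\sigma^{(r)}$ preserves $h$ and $n$, so the second identity follows.

The third identity is proved in the same way, with $R\subseteq J$. This time $\psi_R$ moves past a factor of degree $a$ in the numerator and past $b-n$ contractions in the denominator. We obtain $(\phi,\sigma^{(r)}\phi')=(-1)^{rh}(\tau^{(r)}\phi,\phi')$. This is the required formula, because $\tau^{(r)}$ preserves $h$ and lowers $n$ by $r$.

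The only sign in \eqref{eq:adjoint} depends on $h$ alone, and $h$ is preserved by $\sigma$ and $\tau$. Hence the pairings of $F_{a+r,b-r-s}$ with $F'_{c+s,b-r-s}$ assemble to a map of complexes $\bS'(c,b)[b]\to\bS(a,b)^\vee$. It matches the bar differential of each complex with the transpose of the cobar differential of the other. It is a quasi-isomorphism for $\partial$ on each of the finitely many summands, and hence a quasi-isomorphism.
\end{proof}

\section{Euler characteristics}\label{sec:euler}

From now on $g=2j+1$ and $d=j+1$.

\begin{proposition}\label{prop:euler}
For $0\leq a\leq j$ we have $\chi\big(\bS(a,j+1-a)\big)=\kappa_a$.
\end{proposition}

\begin{proof}
We may work in characteristic zero. Let $\eta$ be the class of $X_z$ on $C_b$, let $\theta$ be the theta class, and put $y=e^{-\eta}$. By \cite[Chapter~VII, \S5]{ACGH},
\[
\operatorname{ch}(T_{C_b})=g-1+(b-g+1-\theta)e^\eta,\qquad\theta^i\eta^{b-i}=\frac{g!}{(g-i)!}.
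\]
It follows that $c_1(\omega_{C_b})=\theta+(g-1-b)\eta$, and that
\begin{align*}
\operatorname{td}(C_b)&=\Big(\frac{\eta}{1-y}\Big)^{b-g+1}\exp\Big(\frac{\theta y}{1-y}-\frac\theta\eta\Big),\\
\sum_at^a\operatorname{ch}\big(\bw^aM_b\big)&=(1+t)(1+ty)^{g-1-b}\exp\Big(-\frac{\theta ty}{1+ty}\Big).
\end{align*}
The integral of $f_1(\eta)\exp(\theta f_2(\eta))$ is the coefficient of $\eta^b$ in $f_1\cdot(1+\eta f_2)^g$. Set
\[
w=\frac{(1-y)(1+ty)}{y},\qquad v=\frac{dw}{d\eta}=\frac{1+ty^2}{y}.
\]
Then $v^2=\lambda$, where $\lambda=1+2(t+w)+(t-w)^2$. The Riemann--Roch theorem gives
\[
\sum_at^a\chi(F_{a,b})=(1+t)\operatorname*{res}_{\eta=0}\frac{v^g\,d\eta}{w^{b+1}}=(1+t)\operatorname*{res}_{w=0}\frac{\lambda^j\,dw}{w^{b+1}}.
\]
With our grading, the cobar complex multiplies the generating function by $1+w$, and the bar complex multiplies it by $1-w/t$. Hence $\chi(\bS(a,b))$ is the coefficient of $t^{a+1}w^b$ in $(t-w)(1+t)(1+w)\lambda^j$.

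Let $P_j$ and $Q_j$ be the homogeneous components of $\lambda^j$ of degrees $j$ and $j-1$. The component of degree $j+1$ is $(t-w)^2Q_j$, so $P_{j+1}=2(t+w)P_j+2(t-w)^2Q_j$. The number we want is therefore the coefficient of $t^{a+1}w^{i+1}$, where $i=j-a$, in
\[
\tfrac12(t-w)P_{j+1}+tw(t-w)Q_j.
\]
Write $\gamma_n=\binom{2n}{n}$. The generating function for central trinomial coefficients gives
\[
\sum_jP_j=\big((1-2t-2w)^2-4(t-w)^2\big)^{-1/2}=\big((1-4t)(1-4w)\big)^{-1/2},
\]
so $P_j=\sum_{a+i=j}\gamma_a\gamma_it^aw^i$. Applying $\partial_t-\partial_w$ to $\lambda^{j+1}$, we also find
\[
(t-w)Q_j=\frac{(\partial_t-\partial_w)P_{j+1}}{4(j+1)}=\sum_{a+i=j}\frac{a-i}{j+1}\gamma_a\gamma_it^aw^i.
\]
The required coefficient is thus
\[
\frac{\gamma_a\gamma_{i+1}-\gamma_{a+1}\gamma_i}{2}+\frac{a-i}{j+1}\gamma_a\gamma_i=\frac{a-i}{j+1}\cdot\frac{a\gamma_a}{a+1}\cdot\frac{i\gamma_i}{i+1}=\kappa_a.\qedhere
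\]
\end{proof}

\begin{lemma}\label{lem:positive}
We have $\ell=0$ if $\nu=0$, and $\ell>0$ otherwise.
\end{lemma}

\begin{proof}
We first show that $\kappa_1<\dots<\kappa_{j-1}$. In this range $\kappa_i$ has the sign of $2i-j$, so by antisymmetry it suffices to prove $\kappa_{i+1}>\kappa_i$ for $j/2<i\leq j-2$. For $n\geq1$, the ratio
\[
\binom{2n+2}{n+2}\Big/\binom{2n}{n+1}=4-\frac{2(n-1)}{n(n+2)}
\]
lies between $4-2/(n+2)$ and $4$. Hence
\[
\frac{\kappa_{i+1}}{\kappa_i}\geq\Big(1+\frac2i\Big)\Big(1-\frac1{2i+4}\Big)>1.
\]

Now $\ell$ is the sum, over the powers $q=p,p^2,\dots$ not exceeding $j$, of the numbers $\ell_q=\sum_{q\mid i}\kappa_i$. If $q$ divides $j$, then $\ell_q=0$ by antisymmetry. Otherwise, put $m=\lfloor j/q\rfloor$. For $1\leq n\leq m$ we have $1\leq j-nq<(m+1-n)q\leq j-1$, so
\[
2\ell_q=\sum_{n=1}^m\big(\kappa_{(m+1-n)q}-\kappa_{j-nq}\big)>0.
\]
Finally, all of these powers $q$ divide $j$ precisely when $\nu=0$.
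\end{proof}

\section{Syzygies in odd genus}\label{sec:syzygies}

For a $G$-module $T$, write $\Phi(T)=\RG(G,\mathbf X_{j+1}\oo T)$. This functor is $A$-linear and takes short exact sequences to exact triangles. Theorems~\ref{thm:sl2} and~\ref{thm:duality} give
\begin{equation}\label{eq:key}
\begin{gathered}
\Phi(\Sym^{j-1}U)\simeq\bS(j,1)^\vee,\\
\Phi(\D^{j-1}U)[-1]\simeq\bS(0,j+1)^\vee\simeq\bS(j,j+1)[j+1]\simeq0.
\end{gathered}
\end{equation}
The second line uses $b=j+1$, and so it needs the full hypothesis of maximal gonality.

\subsection{Positive characteristic}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
In the monomial bases, the natural map $\D^{j-1}U\to\Sym^{j-1}U$ is diagonal with entries $\binom{j-1}{i}$. It is therefore injective over $W(\kk)$. Let $T$ be its cokernel. By \eqref{eq:key},
\[
\bS(j,1)^\vee\simeq\Phi(T).
\]
By Kummer's theorem, $v_p\binom{j-1}{i}$ counts the carries when $i$ and $j-1-i$ are added in base $p$. The lowest $v_p(j)$ digits of $j-1$ equal $p-1$, so no carry leaves those positions. No carry leaves a position $\geq\lfloor\log_pj\rfloor$ either. Hence $p^\nu$ annihilates $T$, and so it annihilates the cohomology of $\Phi(T)$.

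By Lemma~\ref{lem:koszul}, a minimal free complex for $\bS(j,1)$ has two terms, in degrees $0$ and $1$. Since the cohomology is torsion, the differential is an injective square matrix. This shows that $K_{j,1}=0$. A matrix and its transpose have the same elementary divisors, so $\Phi(T)$ has cohomology only in degree zero, and this cohomology is isomorphic to $K_{j-1,2}$.

It remains to compute its length, which equals $\sum_n\chi\big(\Phi(p^nT/p^{n+1}T)\big)$. A finite dimensional $G_\kk$-module has finite dimensional total cohomology \cite[II.4.10]{jantzen}. The function $\chi\circ\Phi$ is additive on such modules, so it depends only on the character. The sum of the characters of the $p^nT/p^{n+1}T$ contains the weight $j-1-2i$ with multiplicity $v_p\binom{j-1}{i}$. It therefore equals
\[
\sum_{0<i<j/2}\big(v_p(j-i)-v_p(i)\big)\operatorname{ch}\big(\Sym^{j-1-2i}U\big),
\]
which is Jantzen's sum formula for $\SL_2$. By Theorem~\ref{thm:sl2} and Proposition~\ref{prop:euler},
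\[
\chi\big(\Phi(\Sym^{j-1-2i}U\oo\kk)\big)=\chi\big(\bS(j-i,i+1)\big)=\kappa_{j-i}=-\kappa_i.
\]
The length of $K_{j-1,2}$ is thus
\[
\sum_{0<i<j/2}\big(v_p(j-i)\kappa_{j-i}+v_p(i)\kappa_i\big)=\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every smooth projective curve over $\kk$ lifts to $W(\kk)$. By Lemma~\ref{lem:koszul}, the number $\beta(C)$ is the minimal number of generators of the module $K_{j-1,2}$ of a lift. By Theorem~\ref{thm:integral}, this module is a direct sum of $\beta(C)$ cyclic modules, whose lengths lie between $1$ and $\nu$ and add up to $\ell$. Together with Lemma~\ref{lem:positive}, this proves the assertions for arbitrary $j$. If $j<p^2$, then $\nu\leq1$ and $\ell=\sum_{p\mid i}\kappa_i$.
\end{proof}

\subsection{Characteristic zero}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Now $G$-modules are semisimple and $\D^mU\simeq\Sym^mU$. Whenever the terms are defined, Theorems~\ref{thm:sl2} and~\ref{thm:duality} give the two rules
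\[
\bS(n-1,m+1)\simeq\bS(m,n)[1]\ \text{ for }m\geq n,\qquad\bS(g-m-n,n)\simeq\bS(m,n)^\vee[-n].
\]
Put $\bS=\bS(a,b)$. The cohomology of $\bS$ in each degree is the multiplicity space of $\Sym^{a-b}U$ in the cohomology of $\mathbf Y_{j+1}$. The complex $\mathbf Y_{j+1}$ lies in degrees $\geq0$, and the part of bidegree $(a,b)$ of its $\rH^0$ is $\rH^0(F_{a,b})=B_{a,b}$. So $\bS$ has no cohomology in negative degrees, and
\[
\dim\rH^0(\bS)=\dim B_{a,b}-\dim B_{a+1,b-1}.
\]

If $b=1$, then $\bS\simeq0$ by \eqref{eq:key}, in agreement with $\kappa_j=0$. If $b\geq2$, we compute $\bS(a,j+1)$ in two ways. Following
\[
(a,b)\to(j,b)\to(b-1,j+1)\to(a,j+1),
\]
the two rules give $\bS[-a-1]$. Following
\[
(a,b)\to(b-1,a+1)\to(j,a+1)\to(a,j+1),
\]
they give $\bS^\vee[-a-1]$. Hence $\bS\simeq\bS^\vee$, and the cohomology of $\bS$ is concentrated in degree zero. Its dimension is $\kappa_a$ by Proposition~\ref{prop:euler}.
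\end{proof}

\end{document}
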